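# The phase of the inverse Kasteleyn matrix: local statistics and the Gaussian free field for domino tilings with general boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Cohn–Kenyon–Propp conjecture on the local statistics of domino tilings, at every liquid point of a general simply connected region. We also prove the Kenyon–Okounkov Gaussian free field conjecture for smooth limit shapes without facets, for every lattice approximation with bounded height error and bounded winding. This includes regions made of $2\times2$ blocks. Both results come from one observation: a column of the inverse Kasteleyn matrix has no zeros in the sense of the argument principle, and its argument on the boundary is given by the height function.

## 1. Introduction

*Squares* are the unit squares centred at points of $\mathbb Z^2=\mathbb Z[i]$. A square is black if $x_1+x_2$ is even and white otherwise. Their vertices are *corners* and their sides are *edges*. A *region* is a union of squares, bounded by a simple closed curve, that can be tiled by dominoes. Tilings are uniformly random.

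Along an edge with a white square on its left, the height function $h$ changes by $3\pi/4$ if a domino crosses the edge, and by $-\pi/4$ otherwise. Up to sign, this is $\pi/4$ times Thurston's height. Slopes lie in
$$P=\{\rho:|\rho_1|+|\rho_2|\le\pi/2\}.$$
Let $\sigma$ be the surface tension and put $\mathcal LG=\operatorname{div}\nabla\sigma(\nabla G)$. For $\rho$ in the interior $P^\circ$, let $\mu_\rho$ be the ergodic Gibbs measure of slope $\rho$.

For a Jordan domain $\Omega$, write $D_N\to\Omega$ if $\partial D_N/N\to\partial\Omega$ in Hausdorff distance and each compact subset of $\Omega$ eventually lies in $D_N/N$.

**Theorem A.** Let $D_N\to\Omega$ be regions, with $\partial\Omega$ piecewise smooth. Suppose the rescaled boundary heights converge uniformly to admissible boundary data, with limit shape $H$. If $H$ is differentiable at $x_0\in\Omega$ and $\nabla H(x_0)\in P^\circ$, then the tiling seen from any black squares $x_N$ with $x_N/N\to x_0$ converges locally in law to $\mu_{\nabla H(x_0)}$.

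**Theorem B.** Let $\Omega$ be a Jordan domain. Let $H$ be a smooth solution of $\mathcal LH=0$ with $\nabla H\in P^\circ$ on a neighbourhood of $\overline\Omega$. Let $D_N\to\Omega$ be regions such that, for some constant $M$:

1. $|h-NH(\cdot/N)|\le M$ on $\partial D_N$;
2. the tangent angle of $\partial D_N$ oscillates by at most $M$ along one turn.

Let $\mathcal G(x,y)=-\log|x-y|+O(1)$ be the Dirichlet Green function of $\operatorname{div}(D^2\sigma(\nabla H)\nabla\,\cdot\,)$ in $\Omega$. Then for every $\chi\in C_c^\infty(\Omega)$,
$$N^{-2}\sum_v\chi(v/N)\big(h(v)-\mathbb Eh(v)\big)$$
converges in law to a centred Gaussian of variance $\frac12\iint\chi(x)\mathcal G(x,y)\chi(y)\,dx\,dy$.

The function $\mathcal G$ is the Green function of the Kenyon–Okounkov complex structure (§6.1). A union of aligned $2\times2$ blocks has bounded boundary height, so $H=0$ gives the following.

**Corollary C.** If $D_N\to\Omega$ are made of $2\times2$ blocks and satisfy condition 2, their height fluctuations converge to the Dirichlet Gaussian free field of $\Omega$ in the Euclidean structure.

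### Previous results

Theorem A is Conjecture 13.5 of Cohn, Kenyon and Propp [CKP]. Aggarwal [A] proved its analogue for lozenges. For dominoes, to our knowledge, it was known only for special families, such as Temperleyan regions and their variants [K2, R] and Aztec diamonds [CJY].

The free field conjecture is from [KO]. For dominoes it was known for special boundary combinatorics [K2, R] and for integrable regions [CJY, BK]. For lozenges, Huang [H] recently treated a general class of polygons; see also [BGG]. For lozenge limit shapes without facets, Berestycki, Laslier and Ray [BLR] and Laslier [L] *construct* a sequence of regions for which the conjecture holds. Theorem B applies to *every* sequence satisfying conditions 1 and 2. Chelkak and Deiman [CD, §1.1] single out regions made of $2\times2$ blocks as a striking open case.

Theorem B does not cover facets or boundaries of unbounded winding. Theorem A allows both.

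### Method

Our method has two parallels with Chhita and Toninelli's study of domino shuffling as a growth process [CT].

First, they express slopes and speed as *arguments* of holomorphic functions, and prove non-degeneracy from the boundary values of those arguments. They work on the spectral curve. We work on the lattice, in the region itself (Lemma 1).

Second, they use the shuffle as an exact symmetry of the model. Here it supplies the conservation law that identifies the complex structure (Lemma 7).

Our amplitudes are related to the T-graphs of [KS] and the t-holomorphic functions of [CLR]. Identifying correlations from subsequential limits of the kernel follows [CLR]. We also use Minty's monotonicity trick, De Giorgi's improvement of flatness and Widman's hole filling.

## 2. Preliminaries

**The Kasteleyn operator.** Put $Kf(x)=\sum_{k=0}^3i^kf(x+i^k)$. In a region $D$, the matrix $K(w,b)=b-w$, for adjacent white $w$ and black $b$, has an inverse $\mathcal K(b,w)$. By [K1], distinct dominoes $(w_j,b_j)$ are all present with probability
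$$\prod_j(b_j-w_j)\,\det[\mathcal K(b_j,w_k)].\tag{1}$$

The involution $Jf(x)=(-1)^{x_2}\overline{f(x)}$ commutes with $K$. Call $f$ *real* if $Jf=f$. This means $f(x)\in\eta_x\mathbb R$, where $\eta_x=1$ on even rows and $\eta_x=i$ on odd rows. We have $K\eta=0$, and $\eta_w\mathcal K(\cdot,w)$ is real.

Translation by $1$ exchanges the colours and negates heights. Hence every statement about columns of $\mathcal K$ has a version for rows.

**Plane waves.** For $p\in\mathbb C^2$ let
$$(a_0,a_1,a_2,a_3)=(e^{p_1},\,ie^{p_2},\,-e^{-p_1},\,-ie^{-p_2}).$$
Then $Ke^{p\cdot x}=0$ exactly when $\sum a_k=0$, that is, when $p$ lies on the curve
$$\mathcal C:\ \sinh p_1+i\sinh p_2=0.$$

For $\rho\in P^\circ$ there is a unique point $p(\rho)=B(\rho)+i\rho$ of $\mathcal C$ with $B$ real, and it is smooth in $\rho$. Indeed, the equations are
$$\sinh B_1\cos\rho_1=\cosh B_2\sin\rho_2,\qquad \sinh B_2\cos\rho_2=-\cosh B_1\sin\rho_1 .$$
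Their squares form a linear system for $\sinh^2B_j$ with determinant $\cos(\rho_1+\rho_2)\cos(\rho_1-\rho_2)>0$.

Read as a system for $\sin^2\rho_j$, the same equations show that $\mathcal C$ meets the torus $B+i(\mathbb R/2\pi\mathbb Z)^2$ in four points. The corresponding waves are $e^{p\cdot x}$, $Je^{p\cdot x}$ and their products with $(-1)^{x_1+x_2}$.

The angles from $a_k$ to $a_{k+1}$ are $\pi/2\pm\rho_1\pm\rho_2\in(0,\pi)$. So the $a_k$ are the sides of a positively oriented convex quadrilateral, which is cyclic. From $a_0a_2=-1$ and $a_1a_3=1$ we get
$$(a_0+a_1)(a_0+a_3)=2.\tag{2}$$
The diagonals $a_0+a_1$ and $a_1+a_2$ form a positively oriented pair. This has two consequences.

* The number $m(p):=(a_0+a_1)^2$ has positive imaginary part.
* The map $\zeta_\rho(x):=x_1\cosh p_2+ix_2\cosh p_1$ is an orientation-preserving isomorphism $\mathbb R^2\to\mathbb C$.

The vector $\nabla\zeta_\rho$ spans the tangent line of $\mathcal C$ at $p(\rho)$.

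**Surface tension.** The entropy of [CKP] is
$$\mathrm{ent}=-\frac1\pi\sum_k\int_0^{\pi q_k}\log(2\sin t)\,dt,$$
where $2\pi q_k$ is the arc subtended by $a_k$ and $\rho=\frac\pi2(q_3-q_1,\,q_0-q_2)$. We normalise $\sigma=-\frac\pi2\mathrm{ent}$. It is continuous on $P$, and differentiation gives
$$\nabla\sigma=(-B_2,B_1).\tag{3}$$
Since $\zeta_\rho$ preserves orientation, $D^2\sigma$ is positive definite on $P^\circ$. By [CKP], the limit shape is the unique minimiser of $\int_\Omega\sigma(\nabla H)$ among functions with gradient in $P$ and the given boundary values.

**Gibbs measures.** By [KOS], $\mu_\rho$ is given by (1) with kernel $K_\rho^{-1}(b-w)$, where
$$K_\rho^{-1}(x)=\frac1{4\pi^2}\int_{[0,2\pi]^2}\frac{e^{(B+ik)\cdot x}\,dk}{2\sinh(B_1+ik_1)+2i\sinh(B_2+ik_2)} .$$
The standard expansion at the four poles [KOS, §4] gives, for $x_1+x_2$ odd,
$$K_\rho^{-1}(x)=(1+J)\frac{e^{p\cdot x}}{2\pi\zeta_\rho(x)}+O\big(e^{B\cdot x}|x|^{-2}\big).\tag{4}$$

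We write $\square_r(x)$ for the union of the squares whose centres are within sup-distance $r$ of $x$.

## 3. The argument principle

Fix a region $D$ and a white square $w\in D$, called the *source*.

We attach *ghost* black squares to $D$. There is one for each maximal run of consecutive boundary edges bordering the same exterior black square. There is also one diagonally opposite each convex corner of $D$ that lies at a black square. Now every edge of $D$ has one black square beside it, and every corner has two.

Let $\psi$ be real and nonzero on all these black squares. Of the two values at a corner, one lies in $\mathbb R$ and one in $i\mathbb R$. Define the multivalued *phase* $\vartheta=\arg\psi$ by requiring that it change by $\pm\pi/2$ across each corner. Let $\tau$ be the tangent angle of $\partial D$, oriented counterclockwise.

**Lemma 1.** There are such functions $\psi$, arbitrarily close to $\eta_w\mathcal K(\cdot,w)$, with $K\psi=\eta_w\delta_w$ on the white squares of $D$ and the following properties.

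(i) The circulation of $\vartheta$ is $-2\pi$ around $w$, and $0$ around every other white square of $D$.

(ii) Along any arc of $\partial D$ of at most one turn, $\Delta\vartheta=\Delta h-\frac12\Delta\tau+O(1)$, with an absolute constant.

*Proof.* The circulation around a white square $Q$ is $-2\pi$, $0$ or $2\pi$. If it is $-2\pi$, the four terms $i^k\psi(Q+i^k)$ have the same argument, so $K\psi(Q)\ne0$. Thus the circulation is nonnegative except at $w$. The circulation along $\partial D$ is the sum of these, so it is at least $-2\pi$.

Let $\psi_0=\eta_w\mathcal K(\cdot,w)$, extended by zero. It is nonzero on some black square of $D$ with a side on $\partial D$. Otherwise $K\psi_0=\eta_w\delta_w$ on the whole lattice, contradicting $\sum_xK\psi_0(x)=0$.

Starting from such a side, number the boundary edges $0,1,\dots,n$, with edge $n$ equal to edge $0$. Let $\beta_j$ be the black square beside edge $j$. Put $s_j=1$ if $\beta_j$ is in $D$, and $s_j=-1$ if it is a ghost.

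Define $\vartheta_0^*=\arg\psi_0(\beta_0)$. Let $\vartheta^*_{j+1}-\vartheta^*_j$ be $0$ if $\beta_{j+1}=\beta_j$, and $s_{j+1}\pi/2$ otherwise. Checking straight steps, left turns and right turns gives
$$\vartheta^*_{j+1}-\vartheta^*_j=\tfrac\pi8(s_j+s_{j+1})+\tfrac\pi4(s_{j+1}-s_j)-\tfrac12(\tau_{j+1}-\tau_j).$$
The height changes by $s_j\pi/4$ along edge $j$. So $\vartheta^*$ satisfies (ii), and $\vartheta_n^*-\vartheta_0^*=-\pi$.

Let $\psi_1$ solve $K\psi_1=0$ on the white squares of $D$, with value $e^{i\vartheta_j^*}$ at each ghost $\beta_j$ and $0$ at the other ghosts. For small $\varepsilon>0$, the real function
$$\psi=\psi_0+\varepsilon\psi_1+\varepsilon^2\eta$$
vanishes nowhere. Its argument is $\vartheta_j^*$ modulo $2\pi$ for $j=0$ and at each ghost $\beta_j$.

Follow $\vartheta$ along the boundary and put $d_j=(\vartheta_j-\vartheta^*_j)/\pi\in\mathbb Z$, with $d_0=0$.

* A step into a square of $D$ changes $d_j$ by $0$ or $-1$.
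* A step into a ghost changes $d_j$ by $0$ or $+1$, and ends at an even value.

Hence $\lceil d_j/2\rceil$ is nonincreasing, and $d_n\le0$. The boundary circulation $\pi(d_n-1)$ is a multiple of $2\pi$ and is at least $-2\pi$. Therefore $d_n=-1$ and the circulation is exactly $-2\pi$, which gives (i). Also $d_j\in\{-1,0\}$ for all $j$, which gives (ii). ∎

From now on $\psi$ is such a function. Our estimates are uniform in $\varepsilon$, so bounds on $\psi$ pass to $\mathcal K$.

By (i), the function
$$\Theta=\vartheta+\arg(\cdot-w)$$
is single-valued. It has bounded increments, so up to $O(1)$ we may evaluate it at any square or corner.

## 4. Energy estimates

Fix a compact set $\Pi\subset P^\circ$. Constants may depend on it, and we enlarge it slightly when necessary.

A *frame* is a nonvanishing function $E$ such that, within distance $2$ of each white square $Q$ under consideration,
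$$E(x)=c_Q\,e^{p(\rho_Q)\cdot x}\,(1+O(\epsilon_Q)),\qquad\rho_Q\in\Pi .$$
The *errors* $\epsilon_Q$ must be below a small constant.

Since $\nabla\zeta_\rho$ is tangent to $\mathcal C$, Taylor expansion of the logarithm gives:
$$\text{if }|\rho-\rho'|\le\lambda|Q-w|,\text{ then }\frac{e^{p(\rho)\cdot x}}{\zeta_{\rho'}(x-w)}\text{ has error }O(\lambda+|Q-w|^{-2})\text{ at }Q.\tag{5}$$
We use such frames outside $\square_{R_0}(w)$, where $R_0$ is a large constant.

The *amplitude* of $\psi$ at a corner $v$ is the number $F(v)$ such that
$$\psi(b)=(1+J)\big(F(v)E\big)(b)\quad\text{for both black squares }b\text{ at }v.$$
The two real equations are uniformly independent, because $|\rho_1\pm\rho_2|<\pi/2$ on $\Pi$. So $|F(v)|\asymp\max_b|\psi(b)/E(b)|$.

Extend $F$ linearly along edges. It maps the boundary of a black square $b$ into a line that misses $0$. On that boundary, choose $\arg F$ within $\pi/2$ of $\vartheta(b)-\arg E(b)$. These choices agree at corners, since $\vartheta-\arg E$ changes there by less than $\pi$. We obtain
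$$\log F=u+i\theta,\qquad\theta=\vartheta-\arg E+O(1).$$
By Lemma 1, $F$ has winding number zero around every square other than $w$.

Let $\ell_Q$ be the length of the curve $\log F(\partial Q)$, and put $\Phi(t)=\min(t,t^2)$.

**Lemma 2.** Let $g$ be nondecreasing and $1$-Lipschitz. The integral $\oint u\,dg(\theta)$ vanishes around black squares. Around a white square $Q\ne w$,
$$\oint_{\partial Q}u\,dg(\theta)\ \ge\ c\big(\operatorname{osc}_{\partial Q}g(\theta)\big)^2+c\,\Phi(\ell_Q)\mathbf 1_{\{g'=1\text{ on }\theta(\partial Q)\}}-C\epsilon_Q^2.\tag{6}$$

*Proof.* The first claim holds because the image lies in a line.

For the second, suppose first that $E$ is a plane wave. Put $\tilde F=\bar\eta_QE(Q)F$. On side $k$ of $Q$,
$$2\operatorname{Re}(a_k\tilde F)=\bar\eta_Q\,i^k\psi(Q+i^k).$$
The equation $K\psi(Q)=0$ therefore selects a three-dimensional real space of quadrilaterals $\tilde F(\partial Q)$. Constants account for two dimensions.

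The third is spanned by the quadrilateral with sides $i(-1)^k/a_k$. Indeed, evaluating $\sum_k\operatorname{Re}(a_k\tilde F)$ at two opposite vertices gives $\operatorname{Re}\big(i(a_0+a_1)(a_0+a_3)\big)$, which is zero by (2). This quadrilateral is a rotation of the one of slope $-\rho$ from §2. So $F(\partial Q)$ is a point or a positively oriented convex quadrilateral of a shape determined by $\rho$.

A general frame multiplies the vertices by $1+O(\epsilon_Q)$. There are two cases. Either $\ell_Q\le C\epsilon_Q$, and (6) is trivial. Or $F(\partial Q)$ still bounds a positively oriented convex quadrilateral $A$, with comparable sides and angles bounded below.

In the second case $0\notin A$, since the winding number is zero. By Stokes' theorem the integral equals
$$\int_Ag'(\arg z)\,|z|^{-2}\,d^2z .$$

Let $I=\arg A$, and let $t\in I$ be at distance $\delta$ from $\partial I$. The ray of angle $t$ meets $A$ in a chord $[z,z']$ with $|z|\le|z'|$. Both pieces of $A$ cut off by the chord have diameter at least $|z|\sin\delta$. The bounded shape of $A$ then gives $\log|z'/z|\ge c\delta$. So the integral is at least
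$$c\int_Ig'(t)\operatorname{dist}(t,\partial I)\,dt\ge c'(\operatorname{osc}_Ig)^2 .$$

Finally, put $\varrho=\operatorname{diam}A/\operatorname{dist}(0,A)$. If $\varrho\le1$, then $\ell_Q\asymp\varrho$ and $\int_A|z|^{-2}\asymp\varrho^2$. If $\varrho>1$, both are comparable to $1+\log\varrho$. ∎

Let $V$ be a union of squares of $D$ that avoids $w$ and on which $\theta$ is single-valued. If $g(\theta)$ is constant on each component of $\partial V$, summing (6) gives
$$\sum_{\text{edges of }V}|\nabla g(\theta)|^2+\sum_{Q:\ g'=1\text{ on }\theta(\partial Q)}\Phi(\ell_Q)\ \le\ C\sum_{Q\subset V}\epsilon_Q^2.\tag{7}$$

Call a function *$T$-tame* if it differs by $O(1)$ from a function of discrete Dirichlet energy $O(T^2)$. *Tame* means $1$-tame. Averaging over radii and applying Cauchy–Schwarz shows that a tame function on $\square_r$ has bounded oscillation on some contour $\partial\square_{r'}$ with $r/2\le r'\le r$.

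**Lemma 3.** Let $\square_r\subset D$, with $r$ large.

(a) Suppose that $w\notin\square_r$, or that $w$ is the centre and the frame is defined outside $\square_{R_0}$. Suppose also that $\theta$ is single-valued, $\sum\epsilon_Q^2\le C$, and $\operatorname{osc}_{\partial\square_r}\theta\le T$ with $1\le T\le cr$. Then $\theta$ is $T$-tame on $\square_{r/2}$. If $w\notin\square_r$, then also $\sum_{Q\subset\square_{r/2}}\Phi(\ell_Q)\le CT^2$.

(b) Suppose that $w\notin\square_r$, $\epsilon_Q\le\epsilon\le C/r$, and $\theta$ is tame on $\square_r$. Then $\mathcal E:=\sum_{Q\subset\square_{r/4}}\ell_Q^2\le C$. Moreover, for some $\alpha>0$ and all corners $x,y\in\square_{r/8}$,
$$|\log F(x)-\log F(y)|\le C(|x-y|/r)^\alpha(\mathcal E+r^2\epsilon^2)^{1/2}.$$

*Proof.* (a) Subtract a constant so that $|\theta|\le T$ on $\partial\square_r$. Replace $E$ by $Ee^{i\beta}$, where $\beta=0$ near $\square_{r/2}$, $\beta=T+C$ on $\partial\square_r$, and $|\nabla\beta|\le CT/r$. The squared errors now sum to $O(T^2)$. The new argument equals $\theta$ on $\square_{r/2}$ and is below $-\pi$ on $\partial\square_r$.

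Apply (7) with $g'=\mathbf 1_{(-\pi,\infty)\setminus I}$. Here $I$ is empty if $w\notin\square_r$. Otherwise $I=\theta(\partial\square_{R_0})$, an interval of bounded length. Repeat with the signs reversed. The two estimates together give both claims.

(b) Apply (a) on a contour where $\theta$ has bounded oscillation. It shows that the $\ell_Q$ are bounded on $\square_{r/4}$, so $\Phi(\ell_Q)\asymp\ell_Q^2$ and $\mathcal E\le C$.

For $x\in\square_{r/8}$ put $e(s)=\sum_{Q\subset\square_s(x)}\ell_Q^2$. Sum (6) over $\square_t(x)$ with $g$ the identity. The boundary integral is at most the squared length of $\log F(\partial\square_t(x))$. Averaging over $s<t<2s$ gives
$$e(s)\le C\big(e(2s)-e(s)\big)+Cs^2\epsilon^2 .$$
Iteration gives $e(s)\le C(s/r)^{2\alpha}(\mathcal E+r^2\epsilon^2)$. Morrey's Dirichlet growth lemma finishes the proof. ∎

The next lemma compares $\Theta$ with an arbitrary smooth surface. It needs no bound on $|\psi|$, so it applies in frozen regions too.

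**Lemma 4.** Let $V\subset D$ be bounded by a simple lattice curve, contain $\square_{R_0+1}(w)$, and have diameter at most $r$, with $r$ large. Let $G$ be smooth near $V$. Suppose that $\nabla G$ is $\lambda$-Lipschitz with values in $\Pi$, that $|\nabla^3G|\le\lambda/r$, and that $\lambda\le C/r$. If $\Theta\le G$ on $\partial V$, then
$$\sum_{Q\subset V\text{ white}}\max(\Theta-G,0)\,\mathcal LG\ \ge\ -C(1+\lambda r^2).$$
If $\Theta\ge G$ on $\partial V$, the same holds with $\min$ in place of $\max$.

*Proof.* Put $B(x)=B(\nabla G(x))$. At each corner $v$ outside $\square_{R_0}(w)$ or on its boundary, define $F(v)$ using its own frame
$$E_v(x)=e^{iG(x)+B(v)\cdot(x-v)}\big/\zeta_{\nabla G(w)}(x-w).$$

For a black square $b$, the points $F(v)e^{B(v)\cdot(b-v)}$ at its corners lie on a line missing $0$. Join them by segments. This defines on the edges a continuous argument $\theta=\Theta-G+O(1)$ and a one-form $du$. Around black squares, $\oint g(\theta)\,du=0$.

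Around a white square $Q$, the form $du$ has period
$$\kappa_Q=-\sum_vB(v)\cdot(b'-b),$$
where $b,b'$ are the successive neighbours of $Q$ at its corner $v$. This sum is the midpoint rule for the circulation of $-B$ around a diamond of area $2$. By (3),
$$\kappa_Q=2\mathcal LG(Q)+O(\lambda/r).$$

Starting at a corner $v_Q$, rescale the four segments around $Q$ by positive factors so that they join. They form a path $z_0,z_1,z_2,z_3,e^{\kappa_Q}z_0$, along which
$$\oint_{\partial Q}g(\theta)\,du=g(\theta(v_Q))\,\kappa_Q-\int u\,dg(\theta).$$
Moving the endpoint to $z_0$ changes $u$ by at most $|\kappa_Q|$ on each ray. So it changes the last integral by $O(\lambda)$.

By (5), the $z_k$ agree with plane-wave amplitudes up to relative errors $\epsilon_Q=O(\lambda+|Q-w|^{-2})$. The proof of Lemma 2 therefore gives
$$\int u\,dg(\theta)\ge-C(\epsilon_Q^2+\lambda).$$

Take $g$ to be zero below a large constant, constant on $\theta(\partial\square_{R_0}(w))$, and of slope one elsewhere. Then
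$$g(\theta)=\max(\Theta-G,0)+O(1)=O(r).$$
Sum over $V\setminus\square_{R_0}(w)$. The outer boundary contributes nothing. The inner boundary contributes $O(r\lambda)$, since the period of $du$ there is $O(\lambda)$. Hence
$$\sum_Q g(\theta(v_Q))\,\kappa_Q\ge-C(1+\lambda r^2),$$
which gives the claim. The other case is symmetric. ∎

## 5. Local statistics

### 5.1 The phase converges to the limit shape

**Lemma 5.** In the setting of Theorem A, let $w_N/N\to x_0$. After adding constants, $\Theta(N\,\cdot)/N\to H$ locally uniformly in $\Omega$.

*Proof.* Follow a lattice ray from $Nx_0$ to its first boundary point $y_N^0$. Normalise $\Theta(y_N^0)=h(y_N^0)$. Diagonal increments of $\vartheta$ are $\pm\pi/2$, so subsequential limits $\Theta_\infty$ exist and have gradient in $P$.

Given $x\in\Omega$, join $x_0$ to $x$ inside $\Omega$ by finitely many axis-parallel segments. Continue from $Nx$ towards a nearest point of $\partial D_N$ along two segments, stopping at the first boundary point $y_N$.

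Unless they coincide, $y_N^0$ and $y_N$ are then joined by a crosscut with $O_x(1)$ turns. By the theorem of turning tangents, $\tau$ changes by $O_x(1)$ along the boundary between them. So does $\arg(\cdot-w_N)$, by comparison with the crosscut. Lemma 1(ii) gives
$$|\Theta(Nx)-h(y_N)|\le C|Nx-y_N|+O_x(1).$$
Thus $\Theta_\infty$ has the same boundary values as $H$.

Let $G$ be smooth, with gradient in a compact subset of $P^\circ$, and with $G>\Theta_\infty$ near $\partial\Omega$. Apply Lemma 4 to $NG(\cdot/N)$ on a large subdomain, divide by $N^2$, and integrate by parts. This gives
$$\int\nabla\sigma(\nabla G)\cdot\nabla(\Theta_\infty-G)_+\le0 .$$
By mollification, the inequality also holds for locally Lipschitz $G$.

Let $H'=(1-\varepsilon')H+\varepsilon$, with $0<\varepsilon'\ll\varepsilon$ so that $H'>H$. Take
$$G_s=\Theta_\infty+s(H'-\Theta_\infty),\qquad 0<s\le1 .$$
The inequality says that $\int_{\{\Theta_\infty>H'\}}\sigma(\nabla G_s)$ is nondecreasing in $s$. Compare $s=0$ with $s=1$ and let $\varepsilon\to0$:
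$$\int_{\{\Theta_\infty>H\}}\sigma(\nabla\Theta_\infty)\le\int_{\{\Theta_\infty>H\}}\sigma(\nabla H).$$
So $\max(\Theta_\infty,H)$ is a minimiser, and by uniqueness it equals $H$. Likewise $\min(\Theta_\infty,H)=H$. ∎

### 5.2 From flatness to the local limit

Call $(r,\rho)$ *$T$-flat* if $\square_r(w)\subset D$ and $\Theta-\rho\cdot x$ oscillates by at most $T$ on $\partial\square_r(w)$.

**Proposition 6.** Let $w_N\in D_N$ be sources in arbitrary regions, and let $\rho_*\in P^\circ$. Suppose that for every $\varepsilon>0$ there are $r_N\to\infty$ such that $(r_N,\rho_*)$ is eventually $\varepsilon r_N$-flat. Then $\mathcal K(w_N+x,w_N)\to K_{\rho_*}^{-1}(x)$ for every $x$ with $x_1+x_2$ odd.

*Proof.* Let $\Pi\subset P^\circ$ be a closed disc centred at $\rho_*$. Translate the source to $0$ and divide $\psi$ by $\eta_w$.

**Step 1: improvement of flatness.** We claim that there are $\delta,\varepsilon_1,T_*>0$ with the following property. If $(r,\rho)$ is $T$-flat, with $\rho\in\Pi$ and $T_*\le T\le\varepsilon_1r$, then some $(r',\rho')$ is $\frac12\delta T$-flat, where
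$$r'\in[\delta r,2\delta r],\qquad|\rho'-\rho|\le CT/r .$$

Fix a small $\delta$. It suffices to obtain the conclusion along a subsequence of any sequence with $T\to\infty$, $T/r\to0$ and $\rho\to\rho_\infty$.

Apply Lemma 3(a) in the frame $e^{p(\rho)\cdot x}/\zeta_\rho$. After subtracting constants, the functions $T^{-1}(\Theta(rx)-r\rho\cdot x)$ are uniformly within $o(1)$ of a bounded sequence in $H^1([-\frac12,\frac12]^2)$. Let $f$ be a weak limit.

Choose one square contour of radius in $[\frac14,\frac13]$ and one of radius in $[\delta,2\delta]$, each carrying bounded tangential energy. Along a subsequence, the restrictions to these contours converge uniformly to traces of $f$.

Put $\mathcal L_\infty=\operatorname{tr}(D^2\sigma(\rho_\infty)D^2)$. Let $\gamma$ be smooth, with $\mathcal L_\infty\gamma<0$ and with $\gamma>f$ on the outer contour. Apply Lemma 4 to $G=\rho\cdot x+T\gamma(x/r)$ plus the subtracted constant, with $\lambda=O(T/r^2)$. Dividing by $T^2$ gives
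$$\int(f-\gamma)_+\,\mathcal L_\infty\gamma\ge0,$$
so $f\le\gamma$ inside the contour. The reverse comparison holds too. Hence $\mathcal L_\infty f=0$ there.

Interior estimates now give $|\nabla f(0)|\le C$ and
$$\operatorname{osc}_{[-2\delta,2\delta]^2}\big(f-\nabla f(0)\cdot x\big)\le C\delta^2<\delta/4,$$
with $C$ independent of $\delta$. Take $\rho'=\rho+(T/r)\nabla f(0)$, and take $r'$ from the inner contour.

**Step 2: iteration.** Start from $r_0=r_N$, $\rho_0=\rho_*$ and $T_0=\varepsilon r_N$. Put $T_{k+1}=\max(\delta T_k/2,T_*)$. By induction,
$$T_k/r_k\le\max(2^{-k}\varepsilon,\ T_*/r_k),\qquad|\rho_k-\rho_*|\le C(\varepsilon+1/r_k).$$
So the iteration continues while $r_k$ exceeds a fixed constant.

Given a large $R$, choose $\varepsilon=1/R$. For all large $N$ we obtain $r\in[R,R/\delta]$ such that $(r,\rho_*)$ is $C$-flat, with $C$ independent of $R$.

**Step 3: the limit.** Write $p=p(\rho_*)$ and $\zeta=\zeta_{\rho_*}$, and use the frame $e^{p\cdot x}/\zeta$. By Lemma 3, $\log F$ has uniformly bounded oscillation on each dyadic annulus between a fixed radius and $R/4$.

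Multiply $\psi$ by $c_N>0$ so that $|F|=1$ at a fixed corner in this range. Then in this range
$$|c_N\psi(x)|\le Ce^{B\cdot x}|x|^C .$$

Let $\square$ be a fixed box whose boundary lies in this range. The function $K(c_N\psi\mathbf 1_\square)$ has sum zero, and it equals $c_N\delta_0$ plus bounded terms near $\partial\square$. So $c_N$ is bounded. Convolving with $K_{\rho_*}^{-1}$ then bounds $c_N\psi$ on $\square$.

A subsequence therefore converges to a nonzero function $cK_{\rho_*}^{-1}+\psi_*$. Here $\psi_*$ is real, $K\psi_*=0$, and $e^{-B\cdot x}\psi_*$ grows polynomially.

The Fourier transform of $e^{-B\cdot x}\psi_*$ is supported at the four points of §2. So on its sublattice, $\psi_*=(1+J)(qe^{p\cdot x})$ for a polynomial $q$ with $K(qe^{p\cdot x})=0$.

Suppose $q\ne0$. Its top homogeneous part is annihilated by $\cosh p_1\,\partial_1+i\cosh p_2\,\partial_2$, so it is a multiple of $\zeta^n$ with $n\ge0$. By (4), the limiting amplitude in the frame $e^{p\cdot x}$ then has winding number $n$ on large contours. But Lemma 1(i) says that this winding number is $-1$.

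Hence $q=0$ and $c\neq0$, and $\psi\to K_{\rho_*}^{-1}$. ∎

**Proof of Theorem A.** Lemma 5 and the differentiability of $H$ at $x_0$ give the hypothesis of Proposition 6, with $r_N$ a small multiple of $N$. This holds for every sequence of sources with $w_N/N\to x_0$. Now apply (1). ∎

## 6. Proof of Theorem B

Write $D=D_N$. Let $d(\cdot)$ denote the distance to the boundary, in $D$ or in $\Omega$ as appropriate.

### 6.1 Regularity of amplitudes

By (3), the equation $\mathcal LH=0$ gives a function $Z$ with $\nabla Z=p(\nabla H)$ and $\operatorname{Im}Z=H$. Put
$$\xi=\cosh p_2\,dx_1+i\cosh p_1\,dx_2,\qquad p=p(\nabla H(x)).$$
Call $f$ *holomorphic* if $df\wedge\xi=0$. This means that $\nabla f$ is tangent to $\mathcal C$ at $p$. By (3), the associated harmonic functions are the solutions of $\operatorname{div}(D^2\sigma(\nabla H)\nabla f)=0$.

The matrix $D^2Z$ is symmetric and its columns are tangent to $\mathcal C$. So the complex slope $p$ is itself holomorphic. This is the Kenyon–Okounkov structure. It has smooth isothermal coordinates near $\overline\Omega$.

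Put $E=e^{NZ(\cdot/N)}$, a frame with errors $O(1/N)$. We write $F$ for the amplitude of a column $\psi$ in the frame $E$, and $F'$ for the amplitude of a row $\varphi$ in the frame $1/E$.

Let $w\in D$ be any source, however close to the boundary. Put $\zeta_w=\zeta_{\nabla H(w/N)}(\cdot-w)$. Let $\theta_w$ be the argument of the amplitude in the frame $E/\zeta_w$. We claim:
$$\theta_w\text{ is tame on }V=D\setminus\square_{R_0}(w),\text{ uniformly in }N\text{ and }w.\tag{8}$$

First, $\arg(\cdot-w)$ oscillates by at most $M+C$ along one turn of $\partial D$. To see this, consider the simple arc $\log(\partial D-w)$. Its tangent angle is $\tau-\arg(\cdot-w)$. By the theorem of turning tangents, this angle changes by $O(1)$ between the lowest and highest points of the arc.

Lemma 1(ii) and conditions 1 and 2 now show that $\theta_w$ has bounded oscillation on $\partial D$. So $\theta_w(\partial V)$ lies in at most two intervals of bounded length. Apply (7) with $g$ constant on these intervals and of slope one elsewhere. By (5), $\sum\epsilon_Q^2\le C$. This proves (8).

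Whenever $r=\min(d(x),|x-w|)$ is large, Lemma 3(b) gives
$$|\log F(y)-\log F(x)|\le C(|x-y|/r)^\alpha\qquad\text{for }|x-y|\le cr.\tag{9}$$

Next let $w/N$ stay in a compact subset of $\Omega$. We claim that, after decreasing $\alpha$,
$$2\pi\bar\eta_w\,E(w)\,\zeta_w(x)F(x)=\exp\Big(O\big(r^{-\alpha}+(r/N)^\alpha\big)+o(1)\Big)\tag{10}$$
for $C\le r=|x-w|\le cN$, where $o(1)$ is uniform as $N\to\infty$.

Work in the frame $E/\zeta_w$. Let $e_j$ be the sum of $\ell_Q^2$ over $\square_{2^{j+1}}(w)\setminus\square_{2^j}(w)$. Lemma 3(b) gives $e_j\le C$. Summing (6) between well-chosen contours, as in that lemma, gives
$$\sum_{i<j<k}e_j\le C(e_i+e_k)+C(4^{-i}+4^k/N^2).$$

Fix $j$. Put $\epsilon=4^{-j}+4^j/N^2$ and $t_n=\sum_{|j'-j|<n}e_{j'}$. Then
$$t_n\le\tfrac C{C+1}\,t_{n+1}+C4^n\epsilon .$$
Iterating until $4^n\asymp\epsilon^{-1/2}$ gives $e_j\le C\epsilon^{c}$.

By Lemma 3(b), the oscillations of the logarithm of the amplitude on these annuli therefore decay geometrically from both ends of the range.

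It remains to identify the constant. By (8) and the smoothness of $H$, Proposition 6 applies along any sequence for which $w/N$ converges in $\Omega$. Together with (4), it gives the constant in (10).

Combining Proposition 6, (9) and (10), we have on compact subsets of $\Omega$
$$|\mathcal K(b,w)\,E(w)/E(b)|\le C/(1+|b-w|).\tag{11}$$

### 6.2 The shuffle gives the complex structure

Let $\psi$ be real on black squares and $\varphi$ real on white squares. Define a real-valued one-form by
$$\omega(\psi,\varphi)(e)=\varphi(w)\,(b-w)\,\psi(b),$$
where the edge $e$ separates $w$ from $b$ and has $w$ on its left. Its circulation is $\varphi K\psi$ around white squares and $\psi K\varphi$ around black squares. So it is closed away from the sources.

**Lemma 7.** Rescale space by $N$. Alternatively, rescale by a factor $1\ll s_N\ll N$ around points $x_N$ with $x_N/N$ convergent, and freeze $\xi$ at the limit point. Suppose that positive multiples of $F$ and $F'$ converge locally uniformly on an open set away from the sources, and denote the limits by the same letters.

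Then the correspondingly normalised forms $\omega$ converge weakly to $2\operatorname{Re}(-iFF'\xi)$, and $FF'\xi$ is a holomorphic one-form.

*Proof.* On side $k$ of a white square $w$,
$$\omega=2\operatorname{Re}(FF'a_k)+\text{cross terms}+o(1).$$
The cross terms carry the factor $(-1)^{w_2}e^{\pm2iNH(w/N)}$. A diagonal step multiplies this factor by approximately $-e^{\pm2i(\rho_1+\rho_2)}\ne1$, so they average to zero.

The form with value $a_k$ on side $k$ has average
$$\tfrac12(a_3-a_1)\,dx_1+\tfrac12(a_0-a_2)\,dx_2=-i\xi .$$
This proves the first claim. With $\nu=-iFF'\xi$, it also gives $\operatorname{Re}d\nu=0$ in the sense of distributions.

Now consider
$$\mathsf Sf(x)=f(x+1)+if(x+i).$$
This is the action of one shuffling step on null functions of $K$. The spider move at a corner combines its two black values. The equation $Kf=0$ says that the two results reaching a white square agree, which is the edge contraction. The two-step shuffle of [CT] corresponds, up to a translation, to $\mathsf S^2$.

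The operator $\mathsf S^2$ preserves colours, commutes with $K$ and $J$, and multiplies $e^{p\cdot x}$ by $m(p)$. So $\omega(\mathsf S^2\psi,\varphi)$ is also closed, and it converges to $2\operatorname{Re}(m\nu)$.

Since $p$ is holomorphic, $dm\wedge\nu=0$. Hence $\operatorname{Re}(m\,d\nu)=0$. As $m$ is not real, $d\nu=0$. A closed continuous $(1,0)$-form is holomorphic. ∎

### 6.3 Reaching the boundary

**Lemma 8.** There is a constant $\Lambda$ with the following property. Take at most four pairs $(\psi_j,\varphi_j)$ of columns and rows. Let $x$ be a corner with $d(x)\ge\Lambda$, and suppose all sources are at distance at least $\Lambda d(x)$ from $x$. Then there is an edge path $\gamma$ from $x$ to $\partial D$, staying within distance $\Lambda d(x)/2$ of $x$, such that
$$\sum_{e\in\gamma}|\omega(\psi_j,\varphi_j)(e)|\le C\,d(x)\,|F_jF_j'(x)|\qquad\text{for every }j.$$

*Proof.* **One step.** We claim that the following holds for all large $L$. Suppose $d(x)\ge L^2$ and the sources are at distance at least $L^2d(x)$. Then there is a path of length at most $Ld(x)$, staying at distance at least $d(x)/L$ from $\partial D$, from $x$ to a corner $y$ with
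$$d(y)\le\tfrac12d(x),\qquad d(y)|F_jF_j'(y)|\le\tfrac12d(x)|F_jF_j'(x)|\quad\text{for all }j .$$

Suppose not, and take counterexamples with $L\to\infty$. Rescale by $d(x)$ around $x$. Along a subsequence, the regions converge in the Carathéodory sense to a simply connected domain $\Omega_\infty\ne\mathbb C$.

By (9) and Lemma 7, the normalised products $F_jF_j'$ converge to zero-free holomorphic functions $g_j$ on $\Omega_\infty$. By (8), each $\arg g_j$ is a bounded function plus a function of finite Dirichlet integral.

Transplant to the unit disc. Then $\arg g_j$ has bounded $L^2$ means on circles, so $\log g_j$ lies in the Hardy space $H^2$. Along almost every radius, all the $\log g_j$ and the Riemann map have finite limits. Along such a radius, the $g_j$ stay bounded and the distance to $\partial\Omega_\infty$ tends to zero. A compact initial piece of this radius gives the required path, a contradiction.

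**Iteration.** Take $\Lambda\gg L^2$ and repeat the step until we reach a corner $y$ with $L\le d(y)<L^2$. By (9), the contributions of the successive steps are bounded by a geometric series with sum $Cd(x)|F_jF_j'(x)|$.

**The last lattice steps.** Let $\Diamond_n$ be the $\ell^1$-ball of squares of radius $n$ around a square at $y$. Let $n_*$ be maximal with $\Diamond_{n_*}\subset D$. It is bounded in terms of $L$.

For each column we show that $|\psi/E|\le C|F(y)|$ on $\Diamond_{n_*+1}\cap D$. By (9), this holds on $\Diamond_{cL}$. Assume it holds on $\Diamond_n$, where $cL\le n\le n_*$ and the outer layer is white.

Let $Q$ be a white square on the open north-east side of that layer. The equation $K\psi(Q)=0$ says that
$$\psi(Q+1)+i\psi(Q+i)=O(|F(y)E(y)|).$$
Suppose one value on this side of the next layer exceeds a sufficiently large multiple of $|F(y)E(y)|$. Then all of them are large, and their successive ratios are close to $i$. So $\vartheta$ increases by $\pi/2$ at each of the $n-1$ diagonal steps.

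Since $\nabla H$ stays in a compact subset of $P^\circ$, the function $\theta_w$ then changes by at least $cn-C$ along this side. But (8) and Cauchy–Schwarz bound that change by $C+C\sqrt n$. This is a contradiction for large $L$.

The other three sides are treated in the same way. The four tips are then bounded by the equations at the white tips. This completes the induction, and the same argument applies to rows.

Since $\Diamond_{n_*}$ touches $\partial D$, we can finish the path inside it at cost $C|F_jF_j'(y)|$. ∎

For sources in a compact subset of $\Omega$, use the normalisation
$$\psi=N\eta_w|E(w)|\,\mathcal K(\cdot,w),\qquad\varphi=N\eta_b|E(b)|^{-1}\mathcal K(b,\cdot).\tag{12}$$
By (9) and (11), their amplitudes have subsequential limits on $\Omega$ away from the sources.

**Lemma 9.** For every such limit, $2\operatorname{Re}(-iFF'\xi)$ has a single-valued primitive $U$ near $\partial\Omega$ that tends to zero at $\partial\Omega$. This convergence is uniform over sources in the compact set. Moreover, $d\cdot|FF'|\to0$ along almost every radius of a uniformisation of $\Omega$.

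*Proof.* Extend $\psi$ and $\varphi$ by zero, so that $\omega=0$ on $\partial D$. Consider the collar between $\partial D$ and a fixed macroscopic contour surrounding the compact set. On it, $U_N=N^{-1}\int\omega$, integrated from $\partial D$, is well defined.

We first show that $U_N$ satisfies a maximum principle. At an interior corner, multiply its four outgoing increments. The four weights $b-w$ have product $-1$. Each of the four adjacent values of $\psi$ and $\varphi$ appears squared, and exactly two of them are imaginary. If none vanishes, the product is negative, so the corner is not a local extremum.

To deal with zeros, replace $\psi,\varphi$ by $\psi+\varepsilon\eta$ and $\varphi+\varepsilon'\eta$. Choose $\varepsilon'/\varepsilon\neq0$ so that the contributions of the two sources to the period cancel. Then let $\varepsilon\to0$.

By Lemma 8 and (11), $U_N$ is bounded on the inner contour, and hence on the whole collar. Its limit $U$ is therefore a bounded harmonic primitive. Lemma 8 also gives, near $\partial\Omega$,
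$$|U|\le C\,d\,|FF'|\asymp d\,|\nabla U| .$$

In a uniformising coordinate $z$, Koebe's theorem shows that the right side is comparable to $(1-|z|)|\nabla_zU|$. By Fatou's theorem and the interior gradient estimate, this tends to zero along almost every radius.

So the bounded harmonic function $U$ has boundary values zero almost everywhere. It is therefore at most $C\log(1/|z|)$ in absolute value, with $C$ depending only on the compact set. ∎

### 6.4 The correlation forms

Put $E_+=E$ and $E_-=JE$. For corners $v,v'$, define four numbers $f_{st}(v,v')$ by
$$N\mathcal K(b,w)=\sum_{s,t=\pm}f_{st}(v,v')\,\frac{E_s(b)}{E_t(w)},$$
for both black squares $b$ at $v$ and both white squares $w$ at $v'$. Then $f_{-s,-t}=\overline{f_{st}}$.

The function $f_{+t}(\cdot,v')$ is a linear combination, with bounded coefficients, of the amplitudes of the two columns (12) with source at $v'$. The same holds for $f_{s+}(v,\cdot)$ and rows. So along a subsequence, the $f_{st}$ converge locally uniformly off the diagonal of $\Omega^2$.

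By (10), the limits satisfy, locally uniformly as $x-y\to0$,
$$f_{++}(x,y)=\frac{1+o(1)}{2\pi\zeta_{\nabla H(y)}(x-y)},\qquad f_{+-}(x,y)=o(|x-y|^{-1}).\tag{13}$$

Put $\xi_+=-i\xi$ and $\xi_-=\overline{\xi_+}$. By Lemma 7, $f_{s+}(y,x)f_{+t}(x,y')\,\xi_+(x)$ is holomorphic in $x\ne y,y'$. By Lemma 9,
$$\sum_{r=\pm}f_{sr}(y,x)f_{rt}(x,y')\,\xi_r(x)$$
has a primitive near $\partial\Omega$ that vanishes on $\partial\Omega$.

For distinct points define
$$W_n=\sum_{\varsigma}\ \sum_{s\in\{\pm\}^n}\ \prod_{j=1}^nf_{s_js_{\varsigma(j)}}(x_j,x_{\varsigma(j)})\,\xi_{s_j}(x_j),$$
where $\varsigma$ runs over the $n$-cycles. We claim that
$$W_n=0\quad(n\ge3),\qquad-\pi^2W_2=\tfrac12\,d_xd_y\mathcal G.\tag{14}$$
In the first variable, the difference of the two sides is a harmonic one-form whose primitive vanishes on $\partial\Omega$. So it suffices to show that its singularities are removable. By conjugation, we need only treat $s_1=+$.

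Let $n\ge3$ and $x_1\to x_j$. Singular terms come only from cycles in which $1$ and $j$ are adjacent. Pair these cycles by exchanging $1$ and $j$. By (13), the leading terms with $s_j=+$ cancel, and everything else is $o(|x_1-x_j|^{-1})$. So the singularity is removable.

Let $n=2$, and use a local holomorphic coordinate. Write the $(+,+)$ part of $-\pi^2W_2$ as $k(z,z')\,dz\,dz'$. By (13), $(z-z')^2k$ extends holomorphically to the diagonal, where it equals $-1/4$. It is symmetric, so
$$k=-\tfrac14(z-z')^{-2}+O(1).$$
This matches the singularity of $\frac12d_xd_y\mathcal G$.

For the mixed part, choose $y'\neq y$ with $f_{++}(y',y)\ne0$, which is possible by (13). The holomorphic form $f_{++}(y',x)f_{+-}(x,y)\xi_+(x)$ is $o(|x-y|^{-1})$, and hence bounded near $y$. So $f_{+-}(x,y)$ is bounded there. The same argument applies to $f_{-+}(y,x)$. This proves (14).

### 6.5 The covariance

Put $\Gamma_N(x,y)=\operatorname{Cov}(h(Nx),h(Ny))$. Let $\mathbf 1_e$ indicate that a domino crosses the edge $e$, and let $w_e,b_e$ be the squares beside $e$. By (1), for $e'\ne e$,
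$$\operatorname{Cov}(\mathbf 1_{e'},\mathbf 1_e)=-(b_e-w_e)\,\omega\big(\mathcal K(\cdot,w_e),\mathcal K(b_e,\cdot)\big)(e').\tag{15}$$
By Lemma 8 and (11), the functions $\Gamma_N$ are locally uniformly Lipschitz off the diagonal.

To control the additive constant, take $x,y\in\Omega$ with $d(x),d(y)\le c|x-y|$. Apply Lemma 8 at $Ny$ to the four pairs $(\mathcal K(\cdot,w),\mathcal K(b,\cdot))$ with $w$ and $b$ at the corner $Nx$. This gives a path $\gamma$.

For each $e\in\gamma$, apply Lemma 8 at $Nx$ to the pair in (15). This is allowed because that lemma permits sources near the boundary. It gives
$$|\operatorname{Cov}(h(Nx),\mathbf 1_e)|\le CNd(x)\max_{b,w}|\mathcal K(b,w_e)\mathcal K(b_e,w)|.$$
Summing over $e\in\gamma$, and using the normalisation (12),
$$|\Gamma_N(x,y)|\le C\,d(x)\,d(y)\sum_{b,w}|F_wF'_b(Ny)|.\tag{16}$$

So $\Gamma_N$ has subsequential limits $\Gamma$ off the diagonal. Average (15) in both edges, as in Lemma 7. This gives $d_xd_y\Gamma=-\pi^2W_2$. By (14) and symmetry,
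$$\Gamma(x,y)=\tfrac12\mathcal G(x,y)+k(x)+k(y)$$
for some function $k$.

By Lemma 9 and (15), the Lipschitz constant of $\Gamma(x,\cdot)$ on a compact set tends to zero as $x\to\partial\Omega$. So $k$ is constant.

Now fix $x$ near the boundary. Let $y$ tend to a distant boundary arc along a radius on which Lemma 9 gives $d\cdot|F_wF_b'|\to0$ for all four pairs. By (16), $\Gamma(x,y)\to0$. Hence $k=0$, and $\Gamma_N\to\frac12\mathcal G$ off the diagonal.

On compact sets, (11) gives $|\operatorname{Cov}(\mathbf 1_e,\mathbf 1_{e'})|\le C(1+|e-e'|)^{-2}$. Sum this along two short macroscopic rays leaving $Nx$ and $Ny$ in opposite directions. We obtain
$$|\Gamma_N(x,y)|\le C+C\,\big|\log(|x-y|+1/N)\big|.\tag{17}$$
By dominated convergence, the variance in Theorem B converges to $\frac12\iint\chi\mathcal G\chi$.

### 6.6 Gaussianity

First suppose $\int\chi=0$. Then $\chi=-\operatorname{div}X$ for a smooth vector field $X$ with compact support in $\Omega$. By summation by parts and (17), our statistic equals
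$$Y_N=\sum_ea(e)\,(\mathbf 1_e-\mathbb E\mathbf 1_e),\qquad a(e)=\frac\pi N\,X(e/N)\cdot\vec e,$$
up to an error that tends to zero in $L^2$. Here $\vec e$ is the unit vector along $e$ with the white square on its left.

Put $\mathbf K(e,e')=(b_e-w_e)\mathcal K(b_e,w_{e'})$. By (1),
$$\log\mathbb E\,e^{t\sum_e a(e)\mathbf 1_e}=\operatorname{Tr}\log\big(1+(e^{ta}-1)\mathbf K\big).$$
So for $n\ge3$, the $n$th cumulant of $Y_N$ is a fixed linear combination of the traces
$$\operatorname{Tr}(a^{n_1}\mathbf K\cdots a^{n_l}\mathbf K),\qquad n_1+\dots+n_l=n,\quad n_j\ge1.$$
By (11), such a trace is $O(N^{2-n}\log N)$ for $l\le2$, and $O(N^{l-n})$ for $l\ge3$. Only the term $l=n$ can survive.

That term is dominated by a constant times $\prod_j|x_j-x_{j+1}|^{-1}$, with cyclic indices, which is locally integrable for $n\ge3$. The oscillating terms average out as in Lemma 7. So its limit is a multiple of $\int W_n(X,\dots,X)$, which is zero by (14). Hence $Y_N$ is asymptotically Gaussian.

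For general $\chi$, write $\chi=\chi_0+(\int\chi)\chi_1$ with $\int\chi_0=0$ and $\int\chi_1=1$. Spread $\chi_1$ evenly over a thin annulus close to the unit circle in the uniformising coordinate. Then $\iint\chi_1\mathcal G\chi_1$ is arbitrarily small. The convergence of variances in §6.5 reduces the claim to the case of $\chi_0$. This proves Theorem B. ∎
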